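\documentclass[11pt,letterpaper]{amsart}
\usepackage{amssymb,amsthm,amsmath}

\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathcal{E}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{maintheorem}{Theorem}
\renewcommand*{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Counting Einstein metrics on the ten-sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that $S^{10}$ carries exactly three non-round doubly warped Einstein metrics, as conjectured by Nienhaus and Wink. Any further Einstein metric of cohomogeneity one on $S^{10}$ has its connected isometry group contained in $SO(3)\times Sp(2)Sp(1)$. This exception is necessary: we construct a fourth metric, which disproves the stronger form of their conjecture.
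\end{abstract}

\maketitle

\section*{Introduction}

An Einstein metric is a Riemannian metric $g$ with $\Ric(g)=\lambda g$ for a constant $\lambda$. Throughout, we count such metrics up to isometry and scaling.

Ziller \cite{Zil82} showed that a homogeneous Einstein metric on an even-dimensional sphere is round. In cohomogeneity one, B\"ohm \cite{Boh98} found infinitely many $SO(d_1+1)\times SO(d_2+1)$-invariant Einstein metrics on $S^{d_1+d_2+1}$ whenever $d_1,d_2\ge2$ and $d_1+d_2\le8$. Foscolo-Haskins \cite{FH17} and Chi \cite{Chi24} added examples on $S^6$ and $S^8$. Nienhaus-Wink \cite{NW} then constructed three non-round Einstein metrics on $S^{10}$, one for each of the pairs $(2,7)$, $(3,6)$, $(4,5)$. With computer assistance, Buttsworth-Hodgkinson \cite{BH} and Wang \cite{Wan26} obtained metrics of the same type on $S^{11}$, $S^{12}$ and $S^{13}$.

These are existence results. On numerical grounds, Nienhaus-Wink conjectured in \cite[Remark 5.5]{NW} that their list is complete, first for the groups $SO(d_1+1)\times SO(d_2+1)$ and then for all cohomogeneity one actions on $S^{10}$. Our main result proves the first conjecture.

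\begin{maintheorem}\label{A}
For each pair $(d_1,d_2)=(2,7),(3,6),(4,5)$, the sphere $S^{10}$ admits exactly one non-round $SO(d_1+1)\times SO(d_2+1)$-invariant Einstein metric.
\end{maintheorem}

The classification extends to all cohomogeneity one actions outside a single family.

\begin{maintheorem}\label{B}
Let a compact connected Lie group $G$ act on $S^{10}$ with cohomogeneity one. Suppose that the action is not equivalent to that of a subgroup of $SO(3)\times Sp(2)Sp(1)$ on the unit sphere of $\R^3\oplus\mathbb H^2$. Then every $G$-invariant Einstein metric is round or one of the three metrics of Theorem \ref{A}.
\end{maintheorem}

The hypothesis cannot be removed, so the second conjecture is false.

\begin{maintheorem}\label{C}
There is an $SO(3)\times Sp(2)Sp(1)$-invariant Einstein metric on $S^{10}$ which is neither round nor one of the metrics of Theorem \ref{A}.
\end{maintheorem}

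We do not determine the number of Einstein metrics for the excluded actions. None of the proofs uses a computer.

\vspace{2mm}

Let us describe the proof of Theorem \ref{A}. Each singular orbit gives a one-parameter family of trajectories of the Einstein ODE. We intersect both families with the plane on which the principal orbit is Einstein. At the relevant crossings, one family traces a decreasing curve and the other an increasing curve, so they meet at most once. This monotonicity amounts to an upper bound for the rotation of the variation field of each family, in the spirit of uniqueness proofs for radial ground states, cf. \cite{Kwo89}. In \cite{NW} the rotation is bounded from below along one explicit trajectory, the cone solution. Here we need bounds along unknown trajectories and at all amplitudes.

A simple barrier works on one side of the plane. On the other side it fails at first order in the amplitude, because $d_1\ne d_2$. The main estimate, Proposition \ref{main}, shows that this loss is covered by a gain made during the preceding quarter turn. The estimate also excludes solutions with five or more crossings. This is a borderline question for the pair $(2,7)$, whose Ricci flat trajectory makes an extra half turn, as Huang \cite{Hua26} proved.

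For Theorem \ref{C} we deform the dimension of the Hopf fibre to zero and use a degree argument. At the end of the deformation the equations decouple and the proof of Theorem \ref{A} applies. As for Chi's metric on $S^8$ \cite{Chi24}, the solution is detected by the linearization at a singular metric modelled on Jensen's Einstein metric on $S^7$.

\vspace{2mm}

\textit{Structure.} Section \ref{S1} recalls the Einstein equations and section \ref{S2} introduces our coordinates. Section \ref{S3} reduces monotonicity to an angle estimate, which is proved in section \ref{S4}. Theorems \ref{A} and \ref{B} follow in section \ref{S5} and Theorem \ref{C} in section \ref{S6}.

\section{Preliminaries}\label{S1}

\subsection{Cohomogeneity one Einstein manifolds}
By Bochner's theorem, a cohomogeneity one Einstein metric on $S^{10}$ has $\lambda>0$. We normalize $\lambda=9$. Write the metric as $dt^2+g_t$, $t\in(0,T)$, and let $L$, $r$ and $V$ be the shape operator, Ricci endomorphism and volume of the principal orbits. The Einstein equations, cf. \cite{EW00}, give
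\begin{equation}\label{Ein}
\begin{gathered}
\dot L=-\tr(L)L+r-9\id,\qquad \tr(\dot L)=-\tr(L^2)-9,\\
\tr(L^2)+\tr(r)-\tr(L)^2=72.
\end{gathered}
\end{equation}
The last equation is the constraint. In the two diagonal settings considered below, \eqref{Ein} is also sufficient. For invariant functions, $\Delta u=V^{-1}\frac{d}{dt}(V\dot u)$.

\subsection{Doubly warped metrics}
Let $d_1+d_2=9$ with $d_i\ge2$, and let $g_t=f_1^2g_{S^{d_1}}+f_2^2g_{S^{d_2}}$. Then $L$ and $r$ have eigenvalues $L_i=\dot f_i/f_i$ and $r_i=(d_i-1)/f_i^2$. Set $k=\sqrt{d_2/d_1}$. By \cite[Theorem 2.3]{Boh98}, for each $\mu>0$ there is a unique solution with
\[
(f_1,\dot f_1,f_2,\dot f_2)(0)=(0,1,\mu,0).
\]
It is smooth in $(t,\mu)$, with $f_1$ odd and $f_2$ even in $t$. We call these solutions the \emph{family $k$}. An invariant Einstein metric on $S^{10}$ is a member of the family $k$ which, read from the other end, is a member of the family $1/k$.

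\section{Coordinate changes}\label{S2}

Let $m=\tr(L)/9$ and $d\tau=\sqrt{1+m^2}\,dt$. A prime denotes $d/d\tau$. Define
\[
X=\sqrt{d_1d_2}\,\frac{r_1-r_2}{\tr(r)},\quad U=\frac{\sqrt{d_1d_2}\,(L_1-L_2)}{9\sqrt{1+m^2}},\quad H=\frac m{\sqrt{1+m^2}}=-\tanh s.
\]
Up to a constant factor, $U$ and $H$ are coordinates used in \cite{NW}. We abbreviate
\begin{gather*}
\gamma=k-\tfrac1k,\qquad Q=1+\gamma X-X^2,\qquad N=8-U^2,\\
D=X-HU,\qquad \rho=X/U,\qquad q=8Q/N.
\end{gather*}
Then $Q=81r_1r_2/\tr(r)^2$, and the constraint reads $\tr(r)=9(1+m^2)N$. Hence $Q,N>0$ and $-1/k<X<k$, and \eqref{Ein} becomes
\begin{equation}\label{ODE}
X'=-2UQ,\qquad U'=ND,\qquad H'=-(1-H^2)(1+U^2).
\end{equation}
In particular,
\begin{equation}\label{aux}
s'=1+U^2,\qquad \rho'=-2Q-N\rho(\rho-H),\qquad q'=2qU(3X-HU-\gamma).
\end{equation}

Exchanging the two factors acts by $(X,U,H,k)\mapsto(-X,-U,H,1/k)$, and reversing time acts by $(X,U,H)\mapsto(X,-U,-H)$. The family $k$ consists of the trajectories emanating from $(k,k,1)$, see \cite[Remark 2.7]{NW}. Along them $(X,U)\ne(0,0)$. Thus the zeros of $X$ and $U$ are simple and alternate, beginning with a zero of $X$.

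For $\mu_P=\sqrt{d_2-1}/3$ the function $f_2$ is constant. This is the \emph{product solution}
\begin{equation}\label{prod}
U=kH,\qquad X=X_P(H)=k\,\frac{(9-k^2)H^2-1}{8-k^2H^2}.
\end{equation}
In general, $L_2$ has the sign of $kH-U$. B\"ohm's Lyapunov function takes the form
\[
E(X,U)=\int_0^X\frac{\xi\,d\xi}{2Q(\xi)}-\frac12\log\frac N8,\qquad E'=-HU^2.
\]
It is invariant under both symmetries. By B\"ohm's Convergence Theorem \cite[Theorem 5.7]{Boh98}, cf. \cite[Remark 2.18]{NW},
\begin{equation}\label{conv}
(X,U)\to(0,0)\ \text{ as }\mu\to0,\ \text{ locally uniformly in }H\in[0,1).
\end{equation}

\begin{remark}\label{linear}
The angle $\psi=\arg(X+iU)$ satisfies
\begin{equation}\label{psi}
\frac{d\psi}{ds}=F(\psi,H)+\frac{U^2(2\gamma X-11X^2+9HXU-2U^2)}{(1+U^2)(X^2+U^2)},
\end{equation}
where $F=8\cos^2\psi-8H\cos\psi\sin\psi+2\sin^2\psi>0$. The last term in \eqref{psi} is non-positive if $\gamma X\le0$.

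The linearization of \eqref{ODE} along $X=U=0$ has the solution
\[
X=\frac{35H^4-30H^2+3}{(1-H^2)^2},\qquad U=-\frac12\frac{dX}{ds}.
\]
Its angle $\psi_0$ solves $d\psi_0/ds=F(\psi_0,H)$ and starts at $\arctan2$. It takes the values $\frac\pi2,\pi,\frac{3\pi}2,\frac{5\pi}2$ at $H=\ell_1,\sqrt{3/5},\ell_2,-\ell_2$, where $\ell_{1,2}^2=(15\pm2\sqrt{30})/35$. Note that $\ell_2>\frac13$.
\end{remark}

\section{The angle of the variation field}\label{S3}

For the family $k$, set
\[
y=(1+U^2)\frac{\partial_\mu X}{2Q}+U\partial_\mu s,\qquad z=\frac{\partial_\mu U}N-D\Big(\partial_\mu s+U\frac{\partial_\mu X}{2Q}\Big),
\]
\[
\chi=Uz+Dy=U\frac{\partial_\mu U}{N}+D\frac{\partial_\mu X}{2Q}.
\]
These quantities do not change if a multiple of the vector field \eqref{ODE} is added to the variation. We may therefore differentiate at fixed $t$ or along any transversal. Linearizing \eqref{ODE} gives
\begin{equation}\label{lin}
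\begin{gathered}
y'=-Nz+NU\chi,\qquad z'=\big(2Q-(1-H^2)U^2\big)y-HNz-ND\chi,\\
\chi'=-HN\chi+(1-H^2)Uy.
\end{gathered}
\end{equation}

Near $t=0$ we have $k-X=ct^2/\mu^2+O(t^4)$ with $c>0$, while $\partial_\mu U$ and $\partial_\mu s$ are $O(t^2)$. Hence $y$ has a positive limit and $z\to0$. Define the continuous angles
\[
\alpha=\arg(y+iz),\qquad\alpha_0=\arg(U-iD),
\]
both tending to $0$ as $\tau\to-\infty$. Then $\chi$ is a positive multiple of $\sin(\alpha-\alpha_0)$.

\begin{definition}
A zero of $X$ (resp.\ $U$) is \emph{monotone} if, when it is continued in $\mu$, the value of $H$ there has negative derivative and the value of $|U|$ (resp.\ $|X|$) has positive derivative.
\end{definition}

\begin{lemma}\label{sections}
We have $\alpha>\alpha_0$ at all times. The $j$-th zero of $X$ is monotone if $\alpha<j\pi-\frac\pi2$ there. The $j$-th zero of $U$ is monotone if $\alpha<j\pi$ there.
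\end{lemma}

\begin{proof}
By \eqref{lin}, $\chi\exp\int HN$ increases where $Uy>0$. This gives $\chi>0$ initially. If $\alpha=\alpha_0$ at some time, then $Uy>0$ in a punctured neighbourhood of it. This is clear if $U\ne0$. If $U=0$, then $y=0$ and $y'=-Nz$ has the sign of $U'=ND\ne0$. Thus there is no first such time.

The angle $\alpha_0$ meets $\frac\pi2+\pi\mathbb Z$ exactly at the zeros of $U$, with derivative $N>0$. So $|\alpha_0-(j-1)\pi|<\frac\pi2$ at the $j$-th zero of $X$, and the hypothesis gives $\chi>0$ and $Uy>0$. Along $\{X=0\}$ we have $\chi=U\partial_\mu U/N$ and $y=U\partial_\mu s$, so this zero is monotone.

At the $j$-th zero of $U$ we have $\alpha_0=j\pi-\frac\pi2$, so $\chi>0$ and $yz<0$. Along $\{U=0\}$ we have $\chi=Xy=X\partial_\mu X/(2Q)$ and $z=-X\partial_\mu s$.
\end{proof}

\begin{remark}\label{interval}
Zeros are simple and stay away from $H=1$, locally uniformly in $\mu$. So for $h>-1$, the set of parameters whose $j$-th zero exists and has $H\ge h$ is closed. If the zero is monotone for one such parameter $\mu_0$ and for all smaller parameters in the set, then the set contains $(0,\mu_0]$.
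\end{remark}

By \eqref{lin},
\[
yz'-zy'=2Qy^2-HNyz+Nz^2-(1-H^2)U^2y^2-N\chi^2.
\]
Hence, with strict inequality whenever $U\neq0$,
\[
\alpha'\le\Theta(\alpha):=2Q\cos^2\alpha-HN\cos\alpha\sin\alpha+N\sin^2\alpha.
\]

\begin{definition}
A locally Lipschitz function $\beta$ is a \emph{barrier} if $\beta'\ge\Theta(\beta)$ almost everywhere. For $\beta=\arg(B+iA)$ this means
\[
\E:=B(A'+HNA-2QB)-A(B'+NA)\ge0.
\]
\end{definition}

If $\alpha\le\beta$ at some time, then $\alpha<\beta$ afterwards for as long as $\beta$ is a barrier. The same holds for a barrier that starts at $\tau=-\infty$ with limit $0$. Indeed, $\partial_\alpha\Theta\to-(8-k^2)<0$ there, so a positive difference $\alpha-\beta$ would grow backwards in time.

For example, by \eqref{aux}, for any constant $c$,
\begin{equation}\label{cbar}
(B,A)=(1,c-\rho)\quad\text{has}\quad\E=N(c-H)(2\rho-c).
\end{equation}

\section{Estimation of the angle ODE}\label{S4}

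\subsection{The first crossings}
Let $\beta_0=\arg\big(X+\frac i4\min(1,q)U\big)$, starting at $0$. It equals $j\pi-\frac\pi2$ at the $j$-th zero of $X$ and $j\pi$ at the $j$-th zero of $U$.

\begin{proposition}\label{first}
The function $\beta_0$ is a barrier outside the region $\{q>1,\ |U|<2|X|\}$. We have $\alpha<\beta_0$ up to and including the first zero of $X$, and up to and including the second zero if $k>1$.
\end{proposition}

\begin{proof}
One computes
\[
\E=\tfrac N{16}(q-1)(U^2-4X^2)\ \text{ if }q\ge1,\qquad \E=\tfrac14q'XU\ \text{ if }q\le1.
\]
If $q\le1$, then $U^2\le8X(X-\gamma)\le(3X-\gamma)^2$ and $X(3X-\gamma)\ge0$. So $q'XU\ge0$ by \eqref{aux}, which proves the first claim. In the exceptional region $8X(X-\gamma)<4X^2$, hence $\gamma X>0$. It only remains to treat the time before the first zero of $X$ when $k>1$.

Initially $q\to0$. While $q\le1$ we have $\alpha_0<\alpha<\beta_0$, so $H-\rho<q/(4\rho)$, that is, $\rho'<0$. Once $q$ reaches $1$, it remains at least $1$, because $q'\ge0$ wherever $q\le1$. From then on $\rho'\le-N(\frac14-H\rho+\rho^2)<0$.

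If $\rho\le\frac12$ when $q$ reaches $1$, the exceptional region is never entered. Otherwise we use $\arctan(1-\rho)$, which is a barrier from $\tau=-\infty$ until $\rho=\frac12$ by \eqref{cbar}. It is at most $\beta_0$ where $q\ge1$, and from $\rho=\frac12$ on we continue with $\beta_0$.
\end{proof}

\subsection{Arcs}
For the rest of this section fix $k<1$, so $k^2\in\{\frac27,\frac12,\frac45\}$, and write $\gamma=-12b$. Then
\[
12bk=1-k^2\le\tfrac57,\qquad bk<0.06,\qquad b<0.112,\qquad k\le48b.
\]

\begin{definition}
An \emph{arc} is one of the following pieces of trajectory, provided that it ends at $H\ge0$:
\begin{enumerate}
\item[(i)] a member of the family $k$, up to its first zero of $U$;
\item[(ii)] a member of the family $1/k$ between its first and second zeros of $U$, with the two factors exchanged.
\end{enumerate}
The corresponding sets of parameters are denoted by $I$ and $\hat I$.
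\end{definition}

Every arc solves \eqref{ODE} for our fixed $k$ and has $U>0$ in its interior. It crosses $\{X=0\}$ once, at a point $(0,a,h)$, and ends at a point $(-x_0,0,H_0)$ with $x_0>0$. In case (ii) the exchange reverses the sign of $(y,z)$, and we subtract $\pi$ from all angles. Then $\alpha<0$ at the start of the arc, by Proposition \ref{first}.

\begin{lemma}\label{small}
On every arc, $U\le kH$.
\end{lemma}

\begin{proof}
Where $HU>k$ we have $D<0$, so $HU$ decreases. Hence $HU\le k$ on the arc. The function $\theta=\rho-bU$ satisfies $d\theta/ds=-\Phi(\theta,U,H)$, where
\[
\Phi=\frac{2Q+N(\rho-H)(\rho+bU)}{1+U^2},\qquad\rho=\theta+bU,\quad X=\rho U.
\]

\textit{Step 1.} If $H\ge0$, $HU\le k$, and $U\le1$ or $X\le k$, then $\partial_U\Phi<0$.

Differentiation shows that $\mathcal G=-U(1+U^2)^2\partial_U\Phi$ equals
\begin{align*}
&22X^2-18HXU+4U^2-bXU^2(23-7U^2)\\
&\qquad+2bHU(2-U^2)(4+U^2)+b^2U^2(1+U^2)(16+U^2).
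\end{align*}
If $X\ge0$ and $U\le1$, then $\mathcal G/U^2\ge22\rho^2-18H\rho+4+b(10H-23\rho)$. This quadratic in $\rho$ is positive at the four corners $(H,b)\in\{0,1\}\times\{0,0.112\}$, and hence throughout.

In the other two cases we use that the fifth term is at least $-18bkU^2$, since $U^2<8$. If $0\le X\le k$ and $U\ge1$, then $22X^2-18HXU\ge-3.7k^2$, so
\[
\mathcal G/U^2\ge4-3.7k^2-34bk>0.
\]
If $X<0$, the fourth term is at least $-10.5|X|U\ge-22X^2-1.3U^2$, so $\mathcal G/U^2\ge4-1.3-18bk>0$.

\textit{Step 2.} Suppose that $U>kH$ on a maximal interval $J$ of the arc. Let $\theta_P(H)$ be the value of $\theta$ on the product solution. As $X$ is convex in $U$ for fixed $\theta$, Step 1 gives
\begin{equation}\label{theta}
\tfrac{d}{ds}(\theta-\theta_P)>\Phi(\theta_P,U,H)-\Phi(\theta,U,H)
\end{equation}
on $J$, provided that $\theta\ge\theta_P$ or $U\le1$. Moreover, $(U-kH)'=N(X-X_P)$ wherever $U=kH$, and this is non-zero because the arc is not the product solution.

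If $J$ begins at a finite time, it follows that $\theta>\theta_P$ there. If $J$ begins at $-\infty$, then $\theta-\theta_P\to0$ and $(1+k^2)\partial_\theta\Phi\to6-3k^2+(8-k^2)bk>0$. So \eqref{theta} again forces $\theta>\theta_P$ initially. By \eqref{theta}, this inequality persists on $J$. Therefore $J$ cannot end at $H>0$, where we would have $(U-kH)'>0$.

So $J$ ends at $U=H=0$. By the time reversal symmetry, $\rho=-\frac1{8H}+O(H)$ there, for the arc as well as for the product solution. Thus $\theta-\theta_P\to0$. But $\partial_\theta\Phi<0$ for very negative $\theta$, so the positive function $\theta-\theta_P$ increases by \eqref{theta}. This is a contradiction.
\end{proof}

For a function $\delta$ on an arc, $(B,A)=(X+U\delta,\,qU/4)$ has
\begin{equation}\label{dbar}
\frac{4\E}{qU^2}=2U(\rho+\delta)(12b+3X-HU)+N\delta(H-2\rho-\delta)-\delta'.
\end{equation}
For $\delta=bU$ the right hand side is $US$, where
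\[
S=9bU^2\rho+2\rho U(3\rho-H)+4bH(4-U^2)+b^2U(16+U^2).
\]

\begin{lemma}\label{arcs}
On every arc $S\ge0$, $x_0\le k/8$ and $H_0\le\sqrt{3/5}$. Moreover, $I=(0,\mu_P]$. As the parameter tends to $0$ in $I$ or $\hat I$, the first zero of $X$ after the arc has $\limsup H\le\ell_2$.
\end{lemma}

\begin{proof}
If $\rho\ge0$, then $2\rho U(3\rho-H)\ge-UH^2/6\ge-8bH$. If $\rho<0$, then $6\rho^2+9bU\rho\ge-16b^2$. Hence $S\ge0$, and $\delta=bU$ gives a barrier. So $\alpha<\pi$ at the end of the arc, and this zero of $U$ is monotone.

By Remark \ref{interval}, $I$ and $\hat I$ are initial intervals, possibly empty. We have $\mu_P\in I$. For $\mu>\mu_P$ we have $L_2<0$ initially, so $\mu\notin I$ by Lemma \ref{small}. The set $\hat I$ is bounded, since it omits the product solution. At the largest parameter of $I$ or $\hat I$ we have $H_0=0$ and $8x_0=\lim U/H\le k$. Monotonicity gives $x_0\le k/8$ in general.

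At the start of an arc, $\psi$ equals $\frac\pi4$ or $0$. By Remark \ref{linear}, $\psi<\psi_0$ while $X\ge0$, so $h<\ell_1$. By \eqref{conv} and \eqref{psi}, we have $\psi\le\psi_0+o(1)$ for $0\le H\le h$ as the parameter tends to $0$. This proves the last claim. Since $H_0$ decreases in the parameter, it also gives $H_0\le\sqrt{3/5}$.
\end{proof}

\subsection{The main estimate}

\begin{proposition}\label{main}
If an arc has $h\ge\frac13$, then the first zero of $X$ after the arc is monotone, provided that it exists.
\end{proposition}

\begin{proof}
We join three barriers.

\vspace{2mm}
\textit{Step 1. The part of the arc with $X\ge0$.} Let
\[
u=\max(H-\rho,0),\qquad\varphi=\tfrac25(u+u^3),\qquad\delta=bU(1+12\varphi).
\]
By \eqref{dbar}, this gives a barrier if
\[
\varphi'\le\frac S{12b}+\varphi\big[N(2H-3\rho)+2U^2(3\rho-H)-12NbU\varphi\big],
\]
where we dropped the non-negative term $(24-2N)bU\varphi$. Where $u=0$, this follows from $S\ge0$. Where $u>0$, we have $u'\le1+H^2-N\rho u$, since $Q\le1$. Using
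\[
(1+3u^2)\rho u+(u+u^3)(2H-3\rho)=2u^2(1+Hu),
\]
it suffices to prove
\begin{align*}
&\tfrac25(1+H^2)(1+3u^2)+2\varphi U^2(H-3\rho)+12NbU\varphi^2\\
&\qquad+U^2\big(\tfrac H3-\tfrac{3\rho}4\big)+\tfrac U{6b}\rho(H-3\rho)\ \le\ \tfrac43H+\tfrac45Nu^2(1+Hu).
\end{align*}
We have $\frac13\le H\le1$, $u\le H$ and $U\le kH$. Moreover,
\[
\tfrac H3-\tfrac{3\rho}4=\tfrac{3u}4-\tfrac{5H}{12}\le\tfrac{27u^2}{80H},\qquad u^2-8\rho(H-3\rho)=(H-5\rho)^2.
\]
Therefore the five terms on the left are at most
\[
\tfrac43H+2.4u^2,\quad0.8k^2u^2(1+u^2),\quad2.56(1-k^2)u^2(1+u^2),\quad0.27u^2,\quad u^2.
\]
Their sum is at most $\frac43H+u^2(5.73+2.06u^2)$. As $N\ge7.2$, the right hand side is at least $\frac43H+5.76u^2(1+u^2)$.

\vspace{2mm}
\textit{Step 2. The part of the arc with $X\le0$.} Set
\[
w=\frac{3bx_0}{1-H_0}\le\tfrac53bk<0.1,\qquad(B,A)=\big(X+bU^2+wU,\ \tfrac14qU-wD\big).
\]
The bound on $w$ follows from Lemma \ref{arcs}. Note that $A>0$.

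We first show that at $X=0$ this angle is at least that of Step 1. It suffices that $w\le\delta_1:=\frac{24}5bah(1+h^2)$. Since $x_0\le k/8$, we have $1\le Q\le(9-k^2)/8$, so $1\le q\le\frac87$. With $\xi=|X|$,
\[
\frac{d(U^2)}{d\xi}=-\frac8q(\xi+HU)\le-7(\xi+H_0U).
\]
Hence $U^2\ge\frac72(x_0^2-X^2)$. Inserting this and integrating again gives $a^2\ge\frac72x_0^2(1+2.9H_0)$. As $h\ge\max(\frac13,H_0)$,
\[
\delta_1/w\ge3.3\,\max(\tfrac13,H_0)\,(1-H_0)\sqrt{1+2.9H_0}.
\]
The right hand side is log-concave on $[0,\frac13]$ and on $[\frac13,\sqrt{3/5}]$, and it exceeds $1.02$ at the three endpoints. So $w\le\delta_1$.

Next, with $M=b(16+U^2)+6X-2HU$, one computes
\[
\frac{4\E}{U^2}=qU(S+wM)+8NbwU(\rho-H)^2-4w(1-H^2)(1+U^2)(\rho+bU+w)
\]
and
\begin{align*}
S+wM={}&U\big[6\rho^2+(9bU+6w)\rho+b^2(16+U^2)\big]-2H\rho U\\
&+H\big[4b(4-U^2)-2wU\big]+bw(16+U^2).
\end{align*}
The first bracket is non-negative because $9bU+6w\le19b$. The second is at least $10b$. Hence $S+wM\ge10bH+16bw$, and $\E\ge0$ if $\rho+bU+w\le0$.

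Otherwise $|X|\le0.16U$. Then $x_0^2\le\frac27U^2+X^2$ gives $x_0\le0.56U$, so $w\le7.5bU\le0.45H$. Since $(1-H^2)(1+U^2)\le1$,
\[
4\E/U^2\ge10bHU-4w(w-3bU)\ge10bHU-18bUw\ge0.
\]
Thus $\alpha<\pi-\arctan w$ at the end of the arc.

\vspace{2mm}
\textit{Step 3. After the arc.} Until the next zero of $X$ we have $-x_0\le X<0$, $U\le0$ and $q\ge1$. Let $R=U/X$ and $v=1-R/2$. Then
\[
R'=N(1-HR)+2QR^2\ge N\big(v^2+(1-H)R\big)>0.
\]
While $R\le2$ we have $U^2\le0.05$. Since $R'\ge N$ for $H\le0$, it follows that $H\ge-0.3$ during this time. On $0\le R\le2$ consider
\[
\pi+\arctan\big(\tfrac R4-\varepsilon v^2\big),\qquad\varepsilon=\frac{3b|X|}{1-H}.
\]
This angle starts at $\pi-\arctan w$. For $(B,A)=(1,\frac R4-\varepsilon v^2)$,
\[
\E=\varepsilon vR'-\varepsilon'v^2+N\varepsilon v^2\big(\tfrac R2-H-\varepsilon v^2\big)-\big(2Q-\tfrac N4\big)v\big(1+\tfrac R2\big).
\]
We have $-\varepsilon'\ge(1+H)\varepsilon$. Furthermore, $U^2\le4X^2$ implies
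\[
2Q-\tfrac N4=24b|X|-2X^2+\tfrac14U^2\le3Nb|X|=N\varepsilon(1-H).
\]
Substituting these bounds gives $\E\ge\varepsilon v^2(1+H-8\varepsilon)$. This is non-negative, because $24b|X|\le\frac5{28}<1-H^2$.

At $R=2$ our barrier equals $\beta_0$, which is a barrier for $R\ge2$ by Proposition \ref{first}. So $\alpha<\frac{3\pi}2$ at the next zero of $X$, and Lemma \ref{sections} applies.
\end{proof}

\section{Proof of the classification theorems}\label{S5}

\begin{proof}[Proof of Theorem \ref{A}]
Existence is \cite[Theorem A]{NW}. For uniqueness, order the factors so that $k<1$. Let $u_j(\mu)$ and $h_j(\mu)$ be the values of $|U|$ and $H$ at the $j$-th zero of $X$ in the family $k$. Define $\hat u_j(\hat\mu)$ and $\hat h_j(\hat\mu)$ in the same way for the family $1/k$. Along an Einstein metric on $S^{10}$, the function $X$ runs from $k$ to $-1/k$. So it has an odd number $\nu$ of zeros, and
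\begin{equation}\label{match}
u_j(\mu)=\hat u_{\nu+1-j}(\hat\mu),\qquad h_j(\mu)=-\hat h_{\nu+1-j}(\hat\mu).
\end{equation}
Suppose that both zeros in \eqref{match} are monotone on intervals of parameters. Then the two sides describe a decreasing and an increasing curve in the $(|U|,H)$-plane. These meet at most once, and they do so transversally.

\vspace{2mm}
\textit{Step 1. If $\nu=1$, the metric is round.} By Proposition \ref{first}, Lemma \ref{sections} and Remark \ref{interval}, the first zeros of both families are monotone and exist on intervals. The same holds for the second zero of the family $1/k$. So there is at most one solution with $\nu=1$, and the round metric is one.

\vspace{2mm}
\textit{Step 2. If $\nu\ge3$, then $\mu\le\mu_P$.} For any $\mu>\mu_P$ we have $U>0$ while $H\ge0$, by Lemma \ref{arcs}. In this range $\alpha<\alpha_0+\pi$. For $X\ge0$ this follows from Proposition \ref{first}. For $X\le0$ it follows from $\alpha_0=\arctan(H-\rho)$ and the barrier $\pi-\arctan\rho$ of \eqref{cbar}. So $\chi>0$. Along $\{H=0\}$ we have $\chi=\partial_\mu E$, and hence $E>E(-k/8,0)$ at $H=0$ for all $\mu>\mu_P$.

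Suppose that such a trajectory closes up with $\nu\ge3$. Seen from the other end, it has two zeros of $U$ in $\{H>0\}$, so $\hat\mu\in\hat I$. Then $E\le E(-x_0,0)\le E(-k/8,0)$ at $H=0$ by Lemma \ref{arcs}, a contradiction.

\vspace{2mm}
\textit{Step 3. There is at most one solution with $\nu=3$.} For $\mu\le\mu_P$, \eqref{prod} gives $h_1(\mu)\ge(9-k^2)^{-1/2}>\frac13$. The product solution has a second zero of $X$. By Proposition \ref{main} and Remark \ref{interval}, the second zero exists and is monotone on $(0,\mu_P]$. Now apply \eqref{match} with $j=2$. Note also that $h_2<\ell_2$ on $(0,\mu_P]$, by Lemma \ref{arcs}.

\vspace{2mm}
\textit{Step 4. There is no solution with $\nu\ge5$.} A parameter with $\hat h_3\ge\ell_2$ gives an arc with $h>\frac13$, so its third zero is monotone by Proposition \ref{main}. If there were such a parameter, Remark \ref{interval} would give $\lim_{\hat\mu\to0}\hat h_3>\ell_2$, contradicting Lemma \ref{arcs}.

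Thus $\hat h_3<\ell_2$ wherever it is defined. Between the third and fourth zeros we have $\gamma X\le0$, so Remark \ref{linear} yields $\hat h_4<-\ell_2$. For $\nu\ge5$, however, Steps 2 and 3 give $\hat h_4\ge\hat h_{\nu-1}=-h_2>-\ell_2$.
\end{proof}

\begin{remark}\label{nondeg}
The three metrics are pairwise non-isometric by \cite[Remark 5.2]{NW}. Our proof also shows that the surfaces swept out by the two families meet transversally, both at these metrics and at the round metric.
\end{remark}

\begin{proof}[Proof of Theorem \ref{B}]
A cohomogeneity one action on an even-dimensional sphere is equivalent to a linear action whose principal orbits are products of spheres, see \cite{Str96} and the description of the linear actions in \cite{GWZ08}. So $G$ acts on $\R^{d_1+1}\oplus\R^{d_2+1}$ with $d_1+d_2=9$ and $0\le d_1\le4$.

By the classification of transitive actions on spheres and our hypothesis, $G$ has a simple normal subgroup $G_2$ which acts transitively on $S^{d_2}$ as $SO(d_2+1)$, $SU(\frac{d_2+1}2)$, $\mathrm{G}_2$ or $\operatorname{Spin}(7)$. It acts trivially on $\R^{d_1+1}$ for dimension reasons. If $d_1\geq1$, there is also a normal subgroup $G_1$ acting transitively on $S^{d_1}$ as $SO(2)$, $SO(3)$, $SU(2)$ or $SO(5)$. It acts trivially on $\R^{d_2+1}$, because the centralizer of $G_2$ there is abelian, and finite if $d_2=8$. The isotropy representation of the even-dimensional factor has no trivial summand. Hence $g_t$ is a product. Each factor $S^n$ is round, a Berger sphere, or $SU(2)$ with a left-invariant metric.

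Let $P$ represent the metric of such a factor relative to the round metric, with eigenvalues $P_i$. Set $\Psi=\log\tr P-\frac1n\log\det P$. From $\dot P=2PL$, \eqref{Ein} and $\tr(PL)^2\le\tr(P)\tr(PL^2)$ we obtain
\[
\Delta\Psi\ge\frac2{n\tr P}\sum_{i<j}(P_i-P_j)(r_i-r_j).
\]
For a Berger sphere, $r_i-r_j$ is a positive multiple of $P_i-P_j$. For $SU(2)$ we have $r_i-r_j=4(P_i-P_j)(P_i+P_j-P_l)/\det P$, where $\{i,j,l\}=\{1,2,3\}$, and Schur's inequality applies. In both cases the sum is positive unless the factor is round. Since $V\dot\Psi\to0$ at both singular orbits, all factors are round.

For $d_1\ge2$ we apply Theorem \ref{A}. For $d_1=0$ the metric is conformally flat and hence round. For $d_1=1$, \eqref{Ein} shows that $f_2^7(1-\dot f_2^2-f_2^2)$ is constant. It vanishes where $S^8$ collapses, and then all sectional curvatures equal $1$, cf. \cite[Remark 5.4]{NW}.
\end{proof}

\section{A fourth metric}\label{S6}

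Consider $g_t=f_1^2g_{S^2}+f_2^2g_v+f_3^2g_h$, where $g_{S^7}=g_v+g_h$ is the splitting into the vertical and horizontal parts of the Hopf fibration $S^7\to S^4$. The Einstein equations are the case $d=3$ of the following family. For $d\in[0,3]$, take \eqref{Ein} with eigenvalues $L_i=\dot f_i/f_i$ of multiplicities $2,d,7-d$, with $V=f_1^2f_2^df_3^{7-d}$, and with
\[
r_1=\frac1{f_1^2},\qquad f_3^2r_2=\frac Ax+Cx,\qquad f_3^2r_3=10+A-(10-C)x,
\]
where
\[
x=\frac{f_2^2}{f_3^2},\qquad A=1+\frac d3,\qquad C=10\,\frac{7-d}{7+d}.
\]
For every $d$, the first equation in \eqref{Ein} implies that $V^2$ times the defect of the constraint is constant. The function $u=\frac12\log x$ satisfies
\[
\Delta u=G(x)/f_3^2,\qquad G(x)=(1-x)(A-10x)/x.
\]
Set $x_J=A/10$. For $d=3$ this is Jensen's metric.

We prescribe $f_1=0$, $\dot f_1=-1$ and $f_i=a_i>0$, $\dot f_i=0$ for $i=2,3$ at $t=T$. The singular part of this initial value problem does not involve $d$. As in the geometric case, there is a unique solution, and it depends smoothly on $(d,a_2,a_3)$.

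At the other end we use $d\sigma=dt/f_3$ and the variables $x$, $p_i=f_3L_i$, $\eta_1=f_3^2/f_1^2$ and $\eta_2=9f_3^2$. With $\kappa=2p_1+dp_2+(6-d)p_3$,
\begin{gather*}
x_\sigma=2x(p_2-p_3),\qquad(p_i)_\sigma=-\kappa p_i+f_3^2r_i-\eta_2,\\
(\eta_1)_\sigma=2\eta_1(p_3-p_1),\qquad(\eta_2)_\sigma=2\eta_2p_3.
\end{gather*}
There is a fixed point $O$ with $x=1$, $p_1=\eta_1=\eta_2=0$ and $p_2=p_3=p$, where $6p^2=A+C$. Its eigenvalues are $2p,2p,-6p,-12p$ and the roots of $\lambda^2+6p\lambda=2(10-A)$. So $O$ is hyperbolic, and its local unstable manifold is a graph over $(x,\eta_1,\eta_2)$.

\begin{definition}
A solution on $(0,T]$ with the above data at $T$ is \emph{admissible} if it tends to $O$ as $t\to0$ and satisfies $L_1<0<L_2<L_3$ on $(0,T)$. Let $\mathcal A$ be the set of the corresponding triples $(d,a_2,a_3)$.
\end{definition}

If $x\equiv x_J$, then after rescaling $f_3$ we recover the doubly warped equations for $S^7\times S^2$.

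\begin{lemma}\label{jensen}
Consider the solution with $x\equiv x_J$ that corresponds to the round doubly warped metric. Let $\phi$ solve the linearized equation for $u$ with $\phi(T)=-1$ and $\dot\phi(T)=0$. Then $\dot\phi>0$ somewhere.
\end{lemma}

\begin{proof}
We have $V\propto\sin^7t\cos^2t$ and $\Delta\phi+\Lambda\phi/\sin^2t=0$, where
\[
\Lambda=\frac{12(10-A)}{10+AC/10}.
\]
Since $A\le2$ and $C\le10$, not both with equality, $\Lambda>8$. In the variable $Y=\cot^2t$ the equation is $4Y(1+Y)\phi_{YY}+(6-8Y)\phi_Y+\Lambda\phi=0$. So $\omega=\phi_Y$ has $\omega(0)>0$ and
\[
(W\omega_Y)_Y=-\frac{(\Lambda-8)W\omega}{4Y(1+Y)},\qquad W=\Big(\frac Y{1+Y}\Big)^{5/2}.
\]
If $\omega\ge0$ everywhere, then $\omega_Y$ is eventually less than a negative constant, which is absurd.
\end{proof}

\begin{remark}\label{touch}
A double zero of $L_1$ or of $L_2-L_3$ makes $f_1$ or $x$ constant, by uniqueness for the corresponding second order equation. At a double zero of $L_2$ we have $\ddot L_2=\dot r_2=-4CxL_3/f_3^2$, which is negative if $L_3>0$.

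Finally, suppose that $x(T)<x_J$ and $r_2(T)=9$. Then $L_2=O((T-t)^3)$, while $L_3$ is positive of order $T-t$. So just before $T$ we have $r_2>9$ and hence $L_2<0$.
\end{remark}

\begin{lemma}\label{compact}
The set $\mathcal A$ is compact, and admissible solutions tend to $O$ uniformly as $t\to0$. They satisfy $f_1(0)>\frac13$, $r_2(T)<9$ and $x(T)<x_J$.
\end{lemma}

\begin{proof}
Below, $c$ denotes positive constants that do not depend on the solution. By \eqref{Ein}, we have $T\le\pi$ and $-9\cot(T-t)\le\tr(L)\le9\cot t$. All $r_i$ are positive, so $\tr(\dot L)\ge-\tr(L)^2-81$. Hence the zero $t_m$ of $\tr(L)$ is at least $1/c$.

Integrating $\frac d{dt}(VL_i)=V(r_i-9)$ gives $L_1\ge-9t$ on $(0,t_m]$ and $L_3\le9\pi$ on $[t_m,T)$. The signs of the $L_i$ and Remark \ref{touch} give the three stated inequalities. In particular $a_2>\frac13$. Moreover,
\begin{align*}
\ddot f_3&\le(12-3\dot f_3^2)/f_3+18t\dot f_3&&\text{on }(0,t_m],\\
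\ddot f_1&\le(1-\dot f_1^2)/f_1+63\pi|\dot f_1|&&\text{on }[t_m,T).
\end{align*}
So $\dot f_3\le c$ on the first interval and, integrating backwards, $|\dot f_1|\le c$ on the second. Thus all $f_i\le c$ and $x\ge1/c$.

On a uniform initial interval, $p_1,\eta_1,\eta_2=O(t^2)$ and $0\le p_2\le p_3\le c$. The constraint then gives $p_3\ge1/c$, so $1/c\le\kappa\le c$. Since $u_\sigma=p_2-p_3$ is bounded and $u_{\sigma\sigma}+\kappa u_\sigma=G(x)$,
\begin{equation}\label{int}
u_\sigma(\sigma)=\int_{-\infty}^\sigma\exp\Big(-\int_\varsigma^\sigma\kappa\Big)G(x(\varsigma))\,d\varsigma.
\end{equation}

Now take a sequence in $\mathcal A$. After passing to a subsequence, the data and $T$ converge. The constraint bounds $r$ and $L$ away from the ends, so the solutions converge on $(0,T]$. The limit satisfies the same estimates and the weak inequalities. By \eqref{int}, its initial value $x(0+)$ is a zero of $G$, and $x(0+)=x_J$ forces $x\equiv x_J$.

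Suppose that $x\equiv x_J$. Then the limit is a doubly warped solution for $(7,2)$ with $U>0$. By the estimates above it emanates from $(k,k,1)$. So it is round, by Step 1 in the proof of Theorem \ref{A}. Along the sequence, with $u_J=\frac12\log x_J$, the decreasing functions $(u-u_J)/(u_J-u(T))$ converge to $\phi$. This contradicts Lemma \ref{jensen}.

Hence $x(0+)=1$. As $x$ is monotone, $x\to1$ uniformly along the sequence as $t\to0$. Then \eqref{int} and the constraint give uniform convergence to $O$. By Remark \ref{touch}, the inequalities for the limit are strict, so it is admissible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
\textit{Step 1. The degree.} Fix $\epsilon>0$ so small that all admissible solutions lie on the local unstable manifold of $O$ while $f_3\le\epsilon$. For data near $\mathcal A$, follow the solution backwards until $f_3=\epsilon$. Let $\Xi_1$ and $\Xi_2$ be its values of $p_1$ and $p_2-p_3$, minus the values on the unstable manifold over the same $(x,\eta_1,\eta_2)$. The constraint determines the remaining variable. So $\Xi=(\Xi_1,\Xi_2)$ vanishes exactly for solutions on that manifold.

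Zeros of $\Xi$ close to $\mathcal A$ are admissible. The inequalities persist near $T$ because $r_2(T)<9$ and $x(T)<x_J$. Near $O$ we have $L_2>0$, and $L_1<0$ because $f_1(0)>\frac13$. Also $\dot u<0$ there, since $u$ has no positive local maximum and no negative local minimum near $O$. By Lemma \ref{compact}, the Brouwer degree of $\Xi(d,\cdot)$ near $\mathcal A$ is therefore defined and independent of $d$.

\vspace{2mm}
\textit{Step 2. For $d=0$ the degree is $\pm1$.} Here $(f_3,f_1)$ decouples and, up to a constant factor in $f_3$, solves the doubly warped equations. For an admissible solution it is round, that is, $f_1=\cos t$ and $f_3=\sqrt{11/6}\sin t$. The function $\Xi_1$ depends only on $a_3$, and its zero is simple by Remark \ref{nondeg}. It remains to find the degree of $\Xi_2$ on this background, as a function of $x(T)\in(x_*,x_J)$. Here $x_*$ is determined by $r_2(T)=9$.

Going backwards from $T$, we have $0<L_2<L_3$ at first. Say that the solution has type (a) if this first fails with $L_2=0$, and type (b) if it first fails with $L_2=L_3$. By Remark \ref{touch}, both types are open conditions and values near $x_*$ have type (a). By Lemma \ref{jensen}, values near $x_J$ have type (b). A solution of neither type is admissible. Indeed, $p_2$ is bounded, so its equation bounds the monotone function $x$, and \eqref{int} gives $x\to1$ and $u_\sigma\to0$.

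Near an admissible solution, let $\bar u$ be the solution on the unstable manifold which agrees with $u$ at $f_3=\epsilon$. Note that $G$ is increasing for $x\ge\frac12$. So backwards in time, while $\dot u\le0$, the function $(u-\bar u)_\sigma$ keeps the sign of $\Xi_2$ and grows in absolute value. If $\Xi_2>0$, then $u_\sigma$ reaches $0$ while $u_\sigma\ge\bar u_\sigma$, so the type is (b). If $\Xi_2<0$, then $u_\sigma\le\Xi_2$ from there on, so the type is (a).

Cover the admissible values by finitely many small disjoint intervals. The type is constant between them and changes overall from (a) to (b). Hence the degrees of $\Xi_2$ on these intervals add up to $1$.

\vspace{2mm}
\textit{Step 3. The metric.} It follows that there is an admissible solution for $d=3$. In this case $p=1$, and the linearization on the unstable space of $O$ is $2\id$. By Poincar\'e's linearization theorem, all variables are analytic functions of $e^{2\sigma}$, and hence of $f_3^2$. So $f_1$ is even in $t$, while $f_2$ and $f_3$ are odd with derivative $1$ at $t=0$. Thus $(f_2^2-f_3^2)/t^4$ is smooth and even. As $t^4g_v$ is a polynomial tensor on $\mathbb H^2$, the metric extends smoothly to $S^{10}$.

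The singular orbit $S^7$ is totally geodesic and has $x(T)<\frac15$, so the metric is not round. By \cite{Zil82}, neither this metric nor those of Theorem \ref{A} are homogeneous. So in each case the principal orbits are those of the full connected isometry group. Here they have three distinct principal curvatures, whereas those of a doubly warped metric have at most two.
\end{proof}

\begin{remark}[On the remaining actions]
By Theorems \ref{A}--\ref{C}, the sphere $S^{10}$ has at least four non-round Einstein metrics of cohomogeneity one, and all but three of them come from subgroups of $SO(3)\times Sp(2)Sp(1)$. We do not know whether there are exactly four.
\end{remark}

\end{document}
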